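\documentclass[11pt]{amsart}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\usepackage{enumerate}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{hyperref}

\def\CC{{\mathbb{C}}}
\def\BB{{\mathcal{B}}}
\def\DD{{\mathcal{D}}}
\def\MM{{\mathcal{M}}}
\def\nn{{\mathfrak{n}}}
\DeclareMathOperator{\Rad}{Rad}
\DeclareMathOperator{\Id}{Id}

\begin{document}

\title{A Singer-Wermer Theorem for Jordan-Banach triples}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $D$ be a derivation, not assumed to be continuous, on a real or complex Jordan-Banach triple $E$, and let $P$ be an ideal of $E$ with semisimple quotient. We prove that:
\begin{enumerate}
\item $D(P)$ is contained in $P$.
\item The derivation induced by $D$ on $E/P$ is continuous.
\end{enumerate}
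Hence every derivation on a Jordan-Banach triple, pair or algebra preserves the Jacobson radical and each primitive ideal. This solves the Singer-Wermer problem for Jordan structures. It generalises theorems of M.P. Thomas \cite{Th88} and A.M. Sinclair \cite{Si} on Banach algebras, and removes the exceptional ideals from a theorem of A.R. Villena \cite{Vi} on Jordan-Banach algebras.
\end{abstract}

\maketitle

\section{Introduction}

By a classical theorem of I.M. Singer and J. Wermer \cite{SiWe}, a continuous derivation on a commutative complex Banach algebra takes its values in the radical. Their conjecture that continuity is superfluous was confirmed by B.E. Johnson \cite{Jo} for semisimple algebras and by M.P. Thomas \cite{Th88} in general. A.M. Sinclair \cite{Si} found the form which the theorem takes without commutativity: a continuous derivation preserves every primitive ideal. For discontinuous derivations, the work of Johnson and Sinclair \cite{JoSi} and Thomas \cite{Th93} leaves room for finitely many exceptional primitive ideals. The assertion that there are none is known as the non-commutative Singer-Wermer conjecture (see \cite{Ma} and \cite[\S 5.2]{Da}).\smallskip

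The subject was carried over to Jordan-Banach algebras by A.R. Villena \cite{Vi}. He showed that a derivation preserves almost all primitive ideals, and deduced that it is continuous when the algebra is semisimple. Jordan versions of the Singer-Wermer and Kleinecke-Shirokov theorems were then investigated by M. Bre\v{s}ar and Villena \cite{BrVi}. The automatic continuity of derivations was studied for Banach-Jordan pairs in \cite{FMZ}, and for JB$^*$-triples in \cite{BaFr} and \cite{PeRu}.\smallskip

All these objects belong to the category of Jordan-Banach triples. In this category, F.J. Fern\'andez-Polo, J.J. Garc\'es and A.M. Peralta \cite{FGP} developed the theory of separating ideals, and obtained a Kaplansky theorem by showing that a triple monomorphism defined on a JB$^*$-triple has zero separating ideal in its domain. Their argument rests on sequences of orthogonal elements. A general Jordan-Banach triple need not contain such sequences, and it may well carry discontinuous derivations. The basic question is then whether the discontinuity is confined to the radical.\smallskip

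\textbf{Problem $\mathbf{(P)}$} \emph{Let $D$ be a derivation on a Jordan-Banach triple $E$. Are the Jacobson radical and the primitive ideals of $E$ invariant under $D$? Does the separating space of $D$ lie in the radical?}\smallskip

We answer both questions affirmatively, with no hypothesis on $E$ or $D$ (Theorem \ref{t main}). The theorem applies in particular to Jordan-Banach pairs and algebras, and to Jordan derivations on Banach algebras, so it contains the associative statement as a special case. There is no evident way back from that case to Problem $(P)$. A derivation acts by commutation on the multiplication algebra of $E$, but this algebra is not complete, and the action need not extend to its closure. We work with inner ideals throughout, and use neither Thomas's theorem nor any classification of Jordan systems.\smallskip

Section \S 2 collects the definitions and proves a Weierstrass preparation theorem for power series over a local Jordan-Banach algebra. Section \S 3 is the core of the paper. There we show that a derivation which moves the radical of a suitable local algebra forces a division property (Theorem \ref{t division}), and that this property is impossible (Theorem \ref{t local}). In Section \S 4 we study the separating spaces of the powers of a derivation and reduce Problem $(P)$ to the local case.\smallskip

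Several ideas are borrowed. The reduction to a local algebra, and the plan of playing the derivation against relations constructed by a limiting process, follow Thomas \cite{Th88,Th93}. Chain conditions come from the stability lemma of N.P. Jewell and Sinclair \cite{JeSi}. The last step of Theorem \ref{t main} is the argument of \cite{Si}, and Lemma \ref{l nil ideal} uses Amitsur's device of adjoining an indeterminate.

\section{A preparation theorem for local Jordan-Banach algebras}

A \emph{Jordan-Banach triple} is a real Banach space $E$ with a continuous trilinear product $\{\cdot,\cdot,\cdot\}$, symmetric in the outer variables, such that
\begin{equation}\label{eq jordan}
[L(a,b),L(x,y)]=L(\{a,b,x\},y)-L(x,\{b,a,y\}),
\end{equation}
where $L(a,b)x=\{a,b,x\}$. Complex Jordan-Banach triples, whether linear or conjugate linear in the middle variable, are included by restriction of scalars. We write $Q(a,b)x=\{a,x,b\}$ and $Q(a)=Q(a,a)$. The \emph{multiplication algebra} $\MM(E)$ is the algebra generated, without any completion, by $\Id$ and the operators $L(a,b)$, $Q(a,b)$. An \emph{ideal} is a subspace invariant under $\MM(E)$. A \emph{derivation} is a linear map $D:E\to E$ with
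$$D\{a,b,c\}=\{Da,b,c\}+\{a,Db,c\}+\{a,b,Dc\}.$$
Note that $[D,W]\in\MM(E)$ for every $W\in\MM(E)$.\smallskip

A Jordan algebra $J$ is a triple for $\{a,b,c\}=(ab)c+(cb)a-(ac)b$. In this case we write $L_ax=ax$, $U_{a,b}=Q(a,b)$ and $U_a=Q(a)$. We shall use the following standard facts (see \cite[\S\S 1--4]{Lo} and \cite{Mc}).

\begin{enumerate}[(F1)]
\item $Q(Q(a)b)=Q(a)Q(b)Q(a)$. For each $y\in E$, the product $\{a,y,b\}$ turns $E$ into a Jordan algebra $E^{(y)}$, the \emph{homotope} at $y$, in which $U_{a,b}=Q(a,b)Q(y)$.

\item A couple $(a,y)$ is \emph{quasi-invertible} if $B(a,y)=\Id-2L(a,y)+Q(a)Q(y)$ is invertible or, equivalently, if $1-a$ is invertible in the unitization of $E^{(y)}$. The \emph{quasi-inverse} $a^y=B(a,y)^{-1}(a-Q(a)y)$ then satisfies
$$Q(a^y)=Q(a)B(y,a)^{-1},\qquad B(y,a)^{-1}=B(-y,a^y)\in\MM(E).$$

\item The \emph{Jacobson radical} $\Rad(E)$ consists of those $a$ for which $(a,y)$ is quasi-invertible for all $y$. It is an ideal, and $E/\Rad(E)$ is \emph{semisimple}, that is, its radical is zero. In a Jordan algebra the radical is the largest ideal $I$ such that $1-a$ is invertible for all $a\in I$.

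\item In a unital Jordan algebra, $a$ is invertible if and only if $U_a$ is, and $U_ab$ is invertible if and only if $a$ and $b$ are. For invertible $a$ we have $a^y=(a^{-1}-y)^{-1}$ whenever either side is defined. If $c$ is invertible, then $J^{(c^{-1})}$ has unit $c$, and the inverse of $a$ in this algebra is $U_ca^{-1}$.

\item (Macdonald's theorem.) A Jordan polynomial identity in three variables, of degree at most one in one of them, holds in all Jordan algebras if it holds in the special ones. In particular, if $p$ and $q$ are polynomials in the same element, then $L_p$ commutes with $L_q$, and $U_{pq}=U_pU_q$.
\end{enumerate}

The spectrum and the holomorphic functional calculus in complex Jordan-Banach algebras are treated in \cite[\S 4.1]{CaRo}. We also record a consequence of Baire's theorem and the identity principle.

\begin{enumerate}
\item[(F6)] Let $\Phi_n:X\to Y$ $(n\geq 1)$ be continuous polynomials between complex Banach spaces, and let $Z$ be a closed subspace of $Y$. If each $x$ in a non-empty open set satisfies $\Phi_n(x)\in Z$ for some $n$, then $\Phi_n(X)\subseteq Z$ for some $n$.
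\end{enumerate}

A closed ideal $S$ of $E$ will be called \emph{stable} if, for every sequence $(W_n)$ in $\MM(E)$, the decreasing sequence $\overline{W_1\cdots W_nS}$ is eventually constant. We say that $E$ is stable if it is a stable ideal of itself. A unital complex Jordan-Banach algebra $J$ is \emph{local} if it has a character $\varphi$ whose kernel $R$ is the set of non-invertible elements. In that case $R=\Rad(J)$, and $R$ consists of quasi-nilpotent elements.\smallskip

For the rest of this section $J$ is local. Let $\BB(J)$ be the algebra of bounded operators on $J$, and put
$$J_n=J[[t]]/(t^n),\qquad \BB_n=\BB(J)[[t]]/(t^n).$$
We norm these algebras by the sum of the norms of the coefficients. The algebra $\BB_n$ acts on $J_n$, and contains $U_h$ for each $h\in J_n$.\smallskip

The next lemma replaces a power series, to any finite order, by a polynomial of degree one. The polynomial depends on the order, and part $(b)$ controls this dependence.

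\begin{lemma}\label{l preparation}
Let $f=\sum_j f_jt^j\in J[[t]]$, with $f_0\in R$ and $f_1\notin R$. For each $n\geq2$ there exist $\zeta_n\in R$ and $c_n\in J\setminus R$ with the following properties, where $p_n=\zeta_n+tc_n$ and $\zeta_n^{[i]}$ denotes the $i$-th power of $\zeta_n$ in $J^{(c_n^{-1})}$.
\begin{enumerate}[$(a)$]
\item $U_fJ_n=U_{p_n}J_n$, and $f_0=\zeta_n^{\,y}$ for some $y\in J$.
\item If $1\leq i\leq n\leq n'$, then $\zeta_{n'}^{[i]}=(\zeta_n^{[i]})^w$ for some $w\in J$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $g_n=\sum_{j<n}f_jt^j$. Choose a closed disc $\Delta$, centred at $0$, in which the only zero of $\varphi\circ g_n$ is the simple zero at the origin. Let $\mathcal{A}$ be the Jordan-Banach algebra of continuous functions $\Delta\to J$ which are holomorphic in the interior. Let $\Omega$ consist of those $h\in\mathcal{A}$ for which $\varphi\circ h$ has exactly one zero $\tau$ in $\Delta$, this zero being simple and interior. The set $\Omega$ is open. It is connected, because the functions $\varphi\circ h$ are precisely those of the form $(t-\tau)e^u$ with $u$ in the disc algebra.

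For $h\in\Omega$ and $j\geq0$ define
$$m_j(h)=\frac{1}{2\pi i}\int_{\partial\Delta}t^j\,h(t)^{-1}\,dt.$$
We have $\varphi(m_j(h))=\tau^j/(\varphi\circ h)'(\tau)$. Thus $m_0(h)$ is invertible, and we can set
$$p_h(t)=t\,m_0(h)^{-1}-U_{m_0(h)^{-1}}\,m_1(h).$$
Since $\varphi(p_h(t))=(\varphi\circ h)'(\tau)(t-\tau)$, the polynomial $p_h$ lies in $\Omega$. We claim that
\begin{equation}\label{eq moments}
m_j(h)=m_j(p_h)\qquad(h\in\Omega,\ j\geq0).
\end{equation}
Both sides are holomorphic in $h$, so it is enough to check this near the function $t1$. If $p=\zeta+tc$ lies in $\Omega$, the expansion of $p^{-1}$ at infinity gives $m_0(p)=c^{-1}$ and $m_1(p)=-U_{c^{-1}}\zeta$. If moreover $y\in\mathcal{A}$ is small, then $h=p^y$ satisfies $h^{-1}=p^{-1}-y$ on $\partial\Delta$. Hence $m_j(h)=m_j(p)$ for all $j$, so that $p_h=p$ and \eqref{eq moments} holds for this $h$. The map $(p,y)\mapsto p^y$, where $p$ has degree at most one and $y\in\mathcal{A}$, has differential $(p,y)\mapsto p+t^2y$ at the point $(t1,0)$. This is an isomorphism onto $\mathcal{A}$. By the inverse function theorem, the functions $p^y$ fill a neighbourhood of $t1$, and the claim follows.

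By \eqref{eq moments}, the restriction of $p_h^{-1}-h^{-1}$ to $\partial\Delta$ extends to a function $y_h\in\mathcal{A}$. Both $p_h$ and $y_h$ depend continuously on $h$. By uniqueness of boundary values,
\begin{equation}\label{eq principal part}
h(t)^{-1}=p_h(t)^{-1}-y_h(t)\qquad(t\in\Delta\setminus\{\tau\}).
\end{equation}
Thus $h(t)=p_h(t)^{y_h(t)}$ for $t\neq\tau$. This remains true at $\tau$ by continuity, since $p_h(\tau)\in R$. We take $p_n=p_{g_n}$. Statement $(a)$ follows from (F2) on passing to Taylor expansions at $\tau=0$.

To prove $(b)$, apply the construction to $h=g_n+\lambda1$ for small $\lambda\neq0$, and write $p_h=\zeta_{n,\lambda}+tc_{n,\lambda}$. Now $\tau\neq0$, so $\zeta_{n,\lambda}$ is invertible. By (F4), the Taylor coefficient of $t^{i-1}$ in $p_h^{-1}$ is $(-1)^{i-1}(\zeta_{n,\lambda}^{[i]})^{-1}$, the power being taken in the homotope with unit $c_{n,\lambda}$. For $i\leq n\leq n'$, the functions $(g_n+\lambda1)^{-1}$ and $(g_{n'}+\lambda1)^{-1}$ have the same coefficient of $t^{i-1}$. Therefore \eqref{eq principal part} gives
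$$(\zeta_{n',\lambda}^{[i]})^{-1}=(\zeta_{n,\lambda}^{[i]})^{-1}-w_\lambda,$$
where $w_\lambda$ is, up to sign, the difference of the coefficients of $t^{i-1}$ in the two functions $y_h$. In other words, $\zeta_{n',\lambda}^{[i]}=(\zeta_{n,\lambda}^{[i]})^{w_\lambda}$. As $\lambda\to0$, the elements $w_\lambda$ converge to some $w$. Since $\zeta_n^{[i]}\in R$, the couple $(\zeta_n^{[i]},w)$ is quasi-invertible, and we may pass to the limit.
\end{proof}

With $n$ fixed, let us write $U'_a=U_aU_{c_n^{-1}}$ for the $U$-operators of the homotope of $J_n$ with unit $c_n$. In that algebra $p_n$ is $\zeta_n+t$, and it divides $\zeta_n^{[n]}$ because $t^n=0$. Explicitly,
\begin{equation}\label{eq factor}
U'_{\zeta_n^{[n]}}=U'_{p_n}U'_{q_n}=U'_{q_n}U'_{p_n},\qquad q_n=\sum_{j<n}(-t)^j\zeta_n^{[n-1-j]}.
\end{equation}

\begin{proposition}\label{p inverse}
Suppose that $J$ is local and stable, and let $f$ be as in Lemma \ref{l preparation}. Then there is an integer $\kappa\geq1$ such that, for all $n,K\geq1$, the element $t^{\kappa K}\Id$ belongs to the closure of $\BB_nU_f^K$ in $\BB_n$.
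\end{proposition}

\begin{proof}
Put $G_i=U_{\zeta_i^{[i]}}$ for $i\geq2$. We have
$$G_{i+1}=U_{\zeta_{i+1}^{[i]}}\,U_{c_{i+1}^{-1}}\,U_{\zeta_{i+1}},$$
and the first factor lies in $G_i\MM(J)$ by Lemma \ref{l preparation}$(b)$ and (F2). By stability, there is $d\geq2$ such that $\overline{G_iJ}=\overline{G_dJ}$ for all $i\geq d$.

Fix $n\geq d$, write $\zeta=\zeta_n$, and let $H$ be the closure of $U_fJ_n=U'_{p_n}J_n$. This is a subspace invariant under multiplication by $t$. By Lemma \ref{l preparation}$(b)$ and \eqref{eq factor},
$$U'_{\zeta^{[d]}}J=G_dJ\subseteq\overline{G_nJ}\subseteq H.$$
So $\zeta^{[2d]}$ and $\zeta^{[4d]}$ belong to $H$. The polynomial $(X^{2d}-t^{2d})^2$ is divisible by $(X+t)^2$, whence
$$\zeta^{[4d]}-2t^{2d}\zeta^{[2d]}+t^{4d}c_n\in U'_{p_n}J_n.$$
It follows that $t^{4d}c_n=\lim_jU_fh_j$ for some $h_j\in J_n$. By (F1),
$$t^{8d}U_{c_n}=\lim_jU_fU_{h_j}U_f .$$
Since $U_{c_n}$ is invertible, we obtain the case $K=1$ with $\kappa=8d$; for $n<d$ there is nothing to prove. The general case follows by induction, because $t$ is central and
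$$t^\kappa\BB_nU_f^K=\BB_nt^\kappa U_f^K\subseteq\overline{\BB_nU_f^{K+1}}.\qedhere$$
\end{proof}

\section{Derivations on stable local algebras}

Throughout this section, $J$ is a stable local algebra and $D$ is a complex linear derivation of the algebra $J$. An element $z\in R$ with $\varphi(Dz)\neq0$ will be called a \emph{parameter}. Our aim is to prove that parameters do not exist.\smallskip

The Taylor maps
$$\theta(x)=\sum_{j\geq0}\frac{t^j}{j!}D^jx,\qquad\theta(W)=\sum_{j\geq0}\frac{t^j}{j!}(\operatorname{ad}D)^jW$$
are homomorphisms from $J$ to $J[[t]]$ and from $\MM(J)$ to $\MM(J)[[t]]$. They satisfy $\theta(Wx)=\theta(W)\theta(x)$ and $\theta(U_a)=U_{\theta(a)}$. If $z$ is a parameter, the results of \S 2 apply to $f=\theta(z)$. By stability, there is also an integer $N=N(z)\geq1$ such that the subspace
$$I(z)=\overline{U_z^nJ}$$
is the same for all $n\geq N$. It contains $z^{2N}$, and $U_zI(z)$ is dense in $I(z)$.\smallskip

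We need one algebraic identity. Put $C_0=U_z$, $C_1=-2L_z$ and $C_2=\Id$.

\begin{lemma}\label{l identity}
For all $a,b\in J$ we have
$$\sum_{\alpha,\beta=0}^2U_{C_\alpha C_\beta a,\,b}\;U_{z^\alpha,z^\beta}=0.$$
\end{lemma}

\begin{proof}
In an associative algebra, the sums $\sum_\alpha(C_\alpha x)z^\alpha$ and $\sum_\alpha z^\alpha(C_\alpha x)$ both vanish. By (F5), the identities
$$\sum_\alpha\{C_\alpha x,z^\alpha,v\}=0,\qquad\sum_\alpha\{z^\alpha,C_\alpha x,z^\beta\}=0$$
hold in $J$. Since the left-hand side of \eqref{eq jordan} is antisymmetric, we also have
$$L(\{x,y,v\},y')+L(\{x,y',v\},y)=L(v,\{y,x,y'\})+L(x,\{y,v,y'\}).$$
Take $x=C_\alpha C_\beta a$, $y=z^\alpha$, $y'=z^\beta$, and sum over $\alpha$ and $\beta$. The $C_\alpha$ commute, so the first three sums vanish. Hence the fourth vanishes too, and we apply it to $b$.
\end{proof}

Fix a parameter $z$ and an integer $K\geq1$. Put $T=U_z^K$ and $k=\kappa K$, where $\kappa$ is given by Proposition \ref{p inverse} for $f=\theta(z)$. Then there are sequences $(\ell_j)$ in $\BB_{k+1}$ with
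\begin{equation}\label{eq ell}
\ell_j\,\theta(T)\longrightarrow t^k\Id .
\end{equation}
The operator $T$ is injective, since $Tx=0$ gives $t^k\theta(x)=0$ in $J_{k+1}$, that is, $x=0$. For $W\in\MM(J)$ we define
$$\DD(W)=\{x\in J: Wx\in TJ\}.$$
By the closed graph theorem, $T^{-1}WA$ is bounded whenever $A$ is a bounded operator with range in $\DD(W)$.\smallskip

Let $0\leq i\leq k$. We say that $W$ has \emph{level $i$} if there is a sequence $(\ell_j)$ satisfying \eqref{eq ell} such that the coefficients of degree less than $i$ in $\ell_j\theta(W)$ tend to zero. Every operator in $\MM(J)$ has level $0$.

\begin{lemma}\label{l level}
Suppose that $W\in\MM(J)$ has level $i$.
\begin{enumerate}[$(a)$]
\item If $i=k$, then $\DD(W)$ is closed.
\item If $i<k$, there is a sequence $(\Lambda_j)$ in $\BB(J)$ with two properties. First, $\|\Lambda_jA\|\to0$ for every $A\in\BB(J)$ with range in $\DD(W)$. Second, $WA$ has level $i+1$ whenever $A\in\MM(J)$ and $\liminf_j\|\Lambda_jA\|=0$.
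\end{enumerate}
\end{lemma}

\begin{proof}
Consider the Banach spaces
$$V=\{(x,u)\in J^2:Wx=Tu\},\qquad
\widehat V=\{(\hat x,\hat u)\in J_{k+1}^2:\theta(W)\hat x=\theta(T)\hat u\}.$$
Taking constant terms defines a bounded operator $\widehat V\to V$. It is surjective, because $(\theta(x),\theta(u))$ lifts $(x,u)$. By the open mapping theorem, each $(x,u)\in V$ has a lift $(\hat x,\hat u)$ whose norm is at most a fixed multiple of $\|x\|+\|u\|$.

Let $\Lambda_j$ be the coefficient of $t^i$ in $\ell_j\theta(W)$. Comparing the coefficients of $t^i$ in $\ell_j\theta(W)\hat x=\ell_j\theta(T)\hat u$, we find numbers $\varepsilon_j\to0$ such that
$$\|\Lambda_jx-\delta_{ik}u\|\leq\varepsilon_j(\|x\|+\|u\|)\qquad((x,u)\in V),$$
where $\delta_{ik}$ is the Kronecker symbol. For $i=k$, a single large $j$ shows that $\|u\|$ is bounded on $V$ by a multiple of $\|x\|$. This proves $(a)$. For $i<k$, the inequality gives the first property in $(b)$. The second holds because the coefficients of degree less than $i$ in $\ell_j\theta(W)\theta(A)$ tend to zero, while the coefficient of $t^i$ is $\Lambda_jA+o(1)$.
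\end{proof}

\begin{theorem}\label{t division}
With the above notation,
$$U_{a_1,b_1}\cdots U_{a_k,b_k}\,a_0\in U_z^KJ$$
for all $a_0,a_1,b_1,\ldots,a_k,b_k\in I(z)$.
\end{theorem}

\begin{proof}
Write $I=I(z)$. For $0\leq m\leq k$, let $F_m$ be the set of elements $U_{a_1,b_1}\cdots U_{a_m,b_m}a_0$ with all entries in $I$. Put $\nu=2Nk+N+2$ and $Y=U_z^\nu$. Then $YJ$ is dense in $I$, and
\begin{equation}\label{eq deep}
U_z^{\nu-2}x=U_{z^{2N}}^m\big(U_z^{\nu-2-2Nm}x\big)\in F_m\qquad(x\in J).
\end{equation}
We prove the following statement by downward induction on $i$:
\begin{equation}\tag{$*_i$}
\hbox{if $W$ has level $i$ and $YJ\subseteq\DD(W)$, then $F_{k-i}\subseteq\DD(W)$.}
\end{equation}
The theorem is $(*_0)$ for $W=\Id$, since $\nu\geq K$. Statement $(*_k)$ follows from Lemma \ref{l level}$(a)$.

Suppose that $i<k$ and that $(*_{i+1})$ holds. Let $W$ be as in $(*_i)$, take $(\Lambda_j)$ from Lemma \ref{l level}$(b)$, and put $m=k-i-1$. We must show that $U_{a,b}F_m\subseteq\DD(W)$ for all $a,b\in I$.\smallskip

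\emph{Claim. Let $b\in I$ be such that, for every $x\in J$,
\begin{equation}\label{eq hypotheses}
U_{Yx,b}\,YJ\subseteq\DD(W)\quad\hbox{and}\quad\liminf_j\|\Lambda_jU_{Yx,b}\|=0.
\end{equation}
Then $U_{a,b}F_m\subseteq\DD(W)$ for all $a\in I$.}\smallskip

The set $\{a\in I:U_{a,b}YJ\subseteq\DD(W)\}$ is a Banach space for the norm
$$|a|=\|a\|+\|T^{-1}WU_{a,b}Y\|.$$
It contains $YJ$, and we let $X$ be the closure of $YJ$ in this norm. The set
$$G=\{a\in X:\liminf_j\|\Lambda_jU_{a,b}\|=0\}$$
is a $G_\delta$ containing $YJ$, so it is residual in $X$. For $a\in G$, the operator $WU_{a,b}$ has level $i+1$, and $YJ\subseteq\DD(WU_{a,b})$. Thus $(*_{i+1})$ gives $U_{a,b}F_m\subseteq\DD(W)$. This condition is linear in $a$, and $X=G+G$. It therefore holds for every $a\in X$.

For $a\in X$ define
$$\rho(a)=\sup\|T^{-1}WU_{a,b}U_{a_1,b_1}\cdots U_{a_m,b_m}a_0\|,$$
where $a_0,a_1,b_1,\ldots,a_m,b_m$ range over the unit ball of $I$. The multilinear map occurring here has closed graph in each variable, so it is bounded. Hence $\rho(a)\leq\gamma|a|$ for some constant $\gamma$.

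We now replace $|a|$ by $\|a\|$ in this inequality. Let $\Sigma$ be the family of the eight operators $C_\alpha C_\beta$ with $(\alpha,\beta)\neq(2,2)$. They commute with $Y$, and Lemma \ref{l identity} gives
$$U_{a,b}Y=-\sum_{(\alpha,\beta)\neq(2,2)}U_{C_\alpha C_\beta a,\,b}\;U_z^{\nu-2}\,U_{z^\alpha,z^\beta}.$$
Together with \eqref{eq deep}, this yields a constant $\gamma'$ such that
\begin{equation}\label{eq iterate}
\rho(a)\leq\gamma\|a\|+\gamma'\sum_{A\in\Sigma}\rho(Aa)\qquad(a\in YJ).
\end{equation}
The operator $U_z$ is quasi-nilpotent, as $U_z^n=U_{z^n}$. So is $L_z$, because it commutes with $U_z$ and $\lambda^2-2\lambda L_z+U_z=U_{\lambda-z}$ is invertible for every $\lambda\neq0$. Thus the members of $\Sigma$ are commuting quasi-nilpotent operators. If $\eta_n$ denotes the largest norm of a product of $n$ of them, then $\eta_n^{1/n}\to0$. By the closed graph theorem, $\rho(Yx)\leq\gamma''\|x\|$ for some constant $\gamma''$. Iterating \eqref{eq iterate}, we get
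$$\rho(Yx)\leq\gamma\|Yx\|\sum_{l<n}(8\gamma')^l\eta_l+\gamma''(8\gamma')^n\eta_n\|x\|.$$
Letting $n\to\infty$, we see that $\rho$ is bounded on $YJ$ by a multiple of the norm of $J$. Since $YJ$ is dense in $I$ and $T^{-1}$ has closed graph, the Claim follows.\smallskip

We apply the Claim twice. If $b=Yx'$, then $U_{Yx,b}=YU_{x,x'}Y$ has range in $\DD(W)$, so \eqref{eq hypotheses} holds. We conclude that
$$U_{a,Yx'}F_m\subseteq\DD(W)\qquad(a\in I,\ x'\in J).$$
Since $YJ\subseteq F_m$, this says that the first condition in \eqref{eq hypotheses} holds for every $b\in I$. The second holds for every $b$ in the set
$$\Big\{b\in I:\liminf_j\sup_{\|x\|\leq1}\|\Lambda_jU_{Yx,b}\|=0\Big\}.$$
This set is a $G_\delta$, and it contains $YJ$ because $\|\Lambda_jY\|\to0$. Hence $U_{a,b}F_m\subseteq\DD(W)$ for all $a\in I$ and all $b$ in a residual subset of $I$. By linearity, the same is true for all $b\in I$.
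\end{proof}

\begin{corollary}\label{c ideal}
For every parameter $z$, the subspace $I(z)$ is a closed ideal of $J$, and there is an integer $m$ such that $a^m\in U_zJ$ for all $a\in I(z)$.
\end{corollary}

\begin{proof}
For the second statement, take $K=1$ and all entries equal to $a$ in Theorem \ref{t division}. For the first, take $K=2N$, $a_1=U_z^Nx$ with $x\in J$, and all the other $a_i,b_i$ $(i\geq1)$ equal to $z^{2N}$. Then $U_{a_1,b_1}=U_z^NL_xU_z^N$, and so
$$U_z^NL_xU_z^nI(z)\subseteq U_z^{2N}J,\qquad n=N+2N(k-1).$$
As $U_z$ is injective, $L_xU_z^nI(z)\subseteq U_z^NJ\subseteq I(z)$. Finally, $U_z^nI(z)$ is dense in $I(z)$.
\end{proof}

The next three lemmas compare different parameters, in order to show that $R$ is nil modulo $I(z)$.

\begin{lemma}\label{l nil ideal}
For every parameter $z$ there is an ideal $\nn(z)$ of $J$, containing $z$ and $I(z)$, all of whose elements are nilpotent modulo $I(z)$.
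\end{lemma}

\begin{proof}
Let $v$ be invertible. Then $z'=U_vz$ is a parameter, and $U_{z'}=U_vU_zU_v$. The operator $U_v$ maps the ideal $I(z')$ homeomorphically onto itself, so $U_zI(z')$ is dense in $I(z')$. Therefore
$$I(z')=\overline{U_z^{N(z)}I(z')}\subseteq I(z),$$
and $z'$ is nilpotent modulo $I(z)$.

Let $z^{(n,y)}$ denote the $n$-th power of $z$ in $J^{(y)}$. By (F5), $(U_vz)^n=U_vz^{(n,v^2)}$. Every invertible $y$ has one-point spectrum, and hence is a square. So for each invertible $y$ there is $n$ with $z^{(n,y)}\in I(z)$. By (F6), a single $n$ works for all $y\in J$.

Put $\bar J=J/I(z)$, and let $\xi$ be an indeterminate. Evaluating at all complex values of $\xi$, we see that the image of $z$ is nilpotent in every homotope of $\bar J[\xi]$. Thus it belongs to $\Rad(\bar J[\xi])$. Let $\nn(z)$ be the preimage in $J$ of the ideal $\bar J\cap\Rad(\bar J[\xi])$. If $b$ lies in the latter ideal, then $1-\xi b$ is invertible in $\bar J[\xi]$. Its inverse in $\bar J[[\xi]]$ is $\sum_n\xi^nb^n$, so $b$ is nilpotent.
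\end{proof}

\begin{lemma}\label{l symmetry}
Let $z$ and $z'$ be parameters. If $z^m\in U_{z'}J$ for some $m\geq1$, then $I(z')\subseteq I(z)$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{l preparation} to $f=\theta(z')$ with $n=m+1$, and write $\zeta=\zeta_n$. There is $h=\sum_jh_jt^j\in J_n$ with $\theta(z)^m=U'_{p_n}h$. Since $z\in\nn(z)$, the coefficients of $\theta(z)^m-t^mv$ in $J_n$ belong to $\nn(z)$, where $v=(Dz)^m$ is invertible. Apply $U'_{q_n}$, use \eqref{eq factor}, and take the coefficient of $t^m$. We find that
$$a:=U'_{\zeta^{[m]}}\big(v-U'_\zeta h_m\big)\in\nn(z).$$
The element in brackets is invertible. By (F1), $U_a$ is a product of copies of $U_\zeta$ and of $U$-operators of invertible elements. By Lemma \ref{l preparation}$(a)$ and (F2), $U_\zeta$ is the product of $U_{z'}$ and an invertible element of $\MM(J)$. All these operators map $I(z')$ onto a dense subspace of $I(z')$. Choosing $j$ with $a^j\in I(z)$, we obtain
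$$I(z')=\overline{U_a^jI(z')}\subseteq\overline{U_{a^j}J}\subseteq I(z).\qedhere$$
\end{proof}

\begin{lemma}\label{l powers}
If $z$ is a parameter, there is $m\geq1$ such that $r^m\in U_zJ$ for all $r\in R$.
\end{lemma}

\begin{proof}
Fix $r\in R$. Choose distinct non-zero scalars $\lambda_1,\lambda_2,\ldots$ such that each $z_i=z+\lambda_ir$ is a parameter, and put $W_i=U_{z_i}^{N(z_i)}$. By stability, there is $n\geq1$ with
$$W_1\cdots W_n1\in\overline{W_1\cdots W_{n+1}J}\subseteq I(z_{n+1}).$$
Modulo $\nn(z_{n+1})$ we have $z_i\equiv(1-\lambda_i/\lambda_{n+1})z$, and these coefficients are non-zero for $i\leq n$. Hence some power of $z$ lies in $\nn(z_{n+1})$. By Lemma \ref{l nil ideal} and Corollary \ref{c ideal}, a higher power lies in $U_{z_{n+1}}J$.

Lemma \ref{l symmetry} now shows that $z_{n+1}$ is nilpotent modulo $I(z)$. Since $z_{n+1}\equiv\lambda_{n+1}r$ modulo $\nn(z)$, the element $r$ is nilpotent modulo $\nn(z)$, and therefore modulo $I(z)$. By (F6), the index of nilpotency is bounded on $R$. Corollary \ref{c ideal} finishes the proof.
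\end{proof}

\begin{theorem}\label{t local}
Every derivation $D$ on a stable local algebra satisfies $\varphi\circ D=0$.
\end{theorem}

\begin{proof}
Since $D1=0$, it suffices to show that there is no parameter. Suppose that $z$ is one. Take $m$ from Lemma \ref{l powers}, and fix $n>2Nm$, where $N=N(z)$. The formula
$$\pi(a)=\sum_j\frac{s^j}{j!}\varphi(D^ja)$$
defines a homomorphism $\pi:J\to\CC[[s]]$, and $\pi(z)$ has order exactly one. Put
$$Z=\{a\in J:\varphi(D^ja)=0\hbox{ for }0\leq j<n\},\qquad H=J\cap U_{\theta(z)}J_n,$$
where $J$ is identified with the constants in $J_n$. The subspace $Z=\pi^{-1}(s^n\CC[[s]])$ has finite codimension and contains $U_z^nJ$. Therefore $z^{2N}\in\overline Z$.

We first observe that $H\subseteq Z$. Indeed, $\Psi(\sum_jh_jt^j)=\sum_j\pi(h_j)(-s)^j$ is a homomorphism from $J[[t]]$ to $\CC[[s]]$ which extends $\pi$, and $\Psi(\theta(z))=\varphi(z)=0$. So $\Psi$ maps $U_{\theta(z)}J[[t]]+t^nJ[[t]]$ into $s^n\CC[[s]]$.

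Let $\Phi$ be the symmetric $m$-linear map on $J$ with $\Phi(x,\ldots,x)=x^m$. By polarization, $\Phi(R,\ldots,R)\subseteq U_zJ$. If $x_1,\ldots,x_m\in Z$ and $a=\Phi(x_1,\ldots,x_m)$, the Leibniz rule shows that $D^ja\in U_zJ$ for $0\leq j<n$. The identity
$$a=\sum_{j<n}\frac{(-t)^j}{j!}\,\theta(D^ja),$$
which holds in $J_n$, then gives $a\in H$. Thus $\Phi(Z,\ldots,Z)\subseteq H$.

For any $A\in\BB(J)$, the subspace $A^{-1}(H)$ is a continuous linear image of the Banach space $\{(x,h)\in J\times J_n:Ax=U_{\theta(z)}h\}$. If it contains $Z$, it has finite codimension, so it is closed and contains $\overline Z$. Applying this to one variable of $\Phi$ at a time, we get $\Phi(\overline Z,\ldots,\overline Z)\subseteq H$. In particular $z^{2Nm}\in H\subseteq Z$. This is impossible, because $\pi(z^{2Nm})$ has order $2Nm<n$.
\end{proof}

\section{Separating spaces for triple derivations}

The \emph{separating space} $\sigma(\Phi)$ of a linear map $\Phi:X\to Y$ between Banach spaces is the set of limits of the convergent sequences $(\Phi x_n)$ with $x_n\to0$. It is a closed subspace of $Y$. If $Z\subseteq Y$ is a closed subspace, then $\Phi$ is continuous modulo $Z$ if and only if $\sigma(\Phi)\subseteq Z$. We shall use the \emph{stability lemma} (\cite[Lemma 1]{JeSi}, see also \cite[\S 5.2]{Da}): if $A_n\in\BB(X)$ and $B_n\in\BB(Y)$ are such that every $\Phi A_n-B_n\Phi$ is continuous, then the sequence $\overline{B_1\cdots B_n\sigma(\Phi)}$ is eventually constant.\smallskip

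Until Theorem \ref{t main}, $E$ denotes a complex Jordan-Banach triple whose product is complex linear in all three variables, and $D$ is a complex linear derivation on $E$. Put $S_0=\{0\}$. Recursively, let $S_j$ be the preimage in $E$ of the separating space of $D^j$, regarded as a map from $E$ to $E/S_{j-1}$. Then $D^i$ is continuous modulo $S_j$ for all $i\leq j$.

\begin{lemma}\label{l separating}
Each $S_j$ is a stable closed ideal of $E$.
\end{lemma}

\begin{proof}
Assume this for $S_{j-1}$. For $W\in\MM(E)$, the commutator $D^jW-WD^j$ is a sum of terms $W'D^i$ with $W'\in\MM(E)$ and $i<j$. It is therefore continuous modulo $S_{j-1}$. Consequently $S_j$ is an ideal, and the stability lemma applies to $S_j/S_{j-1}$.

Given a sequence $(W_n)$ in $\MM(E)$, write $V_n=W_1\cdots W_n$. Choose $n_0$ such that $\overline{V_nS_{j-1}}$ is constant for $n\geq n_0$. Then choose $n_1>n_0$ such that the closure of $W_{n_0+1}\cdots W_nS_j+S_{j-1}$ is constant for $n\geq n_1$. For such $n$,
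$$V_{n_1}S_j\subseteq\overline{V_nS_j+V_{n_0}S_{j-1}}\subseteq\overline{V_nS_j}.\qedhere$$
\end{proof}

\begin{lemma}\label{l finite spectrum}
Every element of a stable closed ideal $S$ of a complex Jordan-Banach algebra $J$ has finite spectrum.
\end{lemma}

\begin{proof}
We work in the unitization $J^1$. Suppose that the spectrum of $b\in S$ contains distinct non-zero points $\lambda_1,\lambda_2,\ldots$, and put $p_n=(b-\lambda_1)\cdots(b-\lambda_n)$. For some $n$, writing $\lambda=\lambda_{n+1}$, we have
$$\overline{U_{p_n}S}=\overline{U_{p_{n+1}}S}\subseteq H:=\overline{U_{b-\lambda}J^1}.$$
Thus $H$ contains $bp_n^2h(b)$ and $(b-\lambda)^2h(b)$ for every polynomial $h$. The two polynomials being multiplied are coprime, so $1\in H$. Hence $U_{b-\lambda}x$ is invertible for some $x$. By (F4), $b-\lambda$ is invertible, a contradiction.
\end{proof}

We note that \emph{an ideal $P$ with semisimple quotient is always closed}. Indeed, let $a\in\overline P$ and $y\in E$. Then $a$ is congruent modulo $P$ to an element $x$ so small that $(x,y)$ is quasi-invertible. Hence $a+P\in\Rad(E/P)=\{0\}$. This argument also applies to real triples.

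\begin{proposition}\label{p corner}
Let $P$ be an ideal of $E$ with semisimple quotient, and let $S$ be a stable closed ideal not contained in $P$. Then there are $y\in E$ and an idempotent $e\in S\setminus P$ of $E^{(y)}$ such that the Peirce subalgebra $J=Q(e)Q(y)E$ of $E^{(y)}$ is stable and local.
\end{proposition}

\begin{proof}
Take $b\in S\setminus P$. By semisimplicity, there is $y$ such that $b+P$ has a non-zero spectral value in $(E/P)^{(y)}$. By Lemma \ref{l finite spectrum}, the spectrum of $b$ in $E^{(y)}$ is finite. The Riesz idempotent of $b$ at that spectral value is an idempotent of $E^{(y)}$ lying in $S\setminus P$.

For any such idempotent $e$, the operator $\Pi_e=Q(e)Q(y)\in\MM(E)$ is a projection onto a closed subalgebra $J_e$ of $E^{(y)}$ with unit $e$, and $J_e=\Pi_eS\subseteq S$. If $J_e$ has a non-trivial idempotent, then this idempotent or its complement lies outside $P$. Calling it $e'$, we have $J_{e'}\subsetneq J_e$. Along a chain $e_1,e_2,\ldots$ obtained in this way, $\Pi_{e_1}\cdots\Pi_{e_n}S=J_{e_n}$, so the process stops by stability. We may therefore assume that $J=J_e$ has no non-trivial idempotents.

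Each $W\in\MM(J)$ is the restriction of some $\widetilde W\in\MM(E)$, and
$$W_1\cdots W_nJ=(\widetilde W_1\Pi_e)\cdots(\widetilde W_n\Pi_e)S.$$
So $J$ is stable. By Lemma \ref{l finite spectrum} and the absence of idempotents, the spectrum of each $x\in J$ is a single point $\varphi(x)$.

Let $x\in J$ be non-invertible and let $v\in J$ be invertible. Write $v=w^2$. Then $U_w^{-1}x$ is non-invertible, so its spectrum is $\{0\}$, and $v+x=U_w(e+U_w^{-1}x)$ is invertible. It follows that the non-invertible elements of $J$ form a subspace, which means that $\varphi$ is linear. Since $\varphi(x^2)=\varphi(x)^2$, it is a character, and $J$ is local.
\end{proof}

We can now solve Problem $(P)$.

\begin{theorem}\label{t main}
Let $D$ be a derivation, not assumed to be continuous, on a real or complex Jordan-Banach triple $E$, and let $P$ be an ideal of $E$ with semisimple quotient. Then
$$D(P)\subseteq P\qquad\hbox{and}\qquad\sigma(D)\subseteq P.$$
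Consequently, $D$ induces a continuous derivation on $E/P$.
\end{theorem}

\begin{proof}
Suppose first that $E$ is complex, with complex trilinear product, and that $D$ is complex linear. We claim that $S_j\subseteq P$ for all $j$. Otherwise, let $j$ be the least index for which this fails. Apply Proposition \ref{p corner} to $S_j$, and write $\Pi=Q(e)Q(y)$.

Put $\beta=Q(e)Dy$. This element belongs to $J$, since $Q(e)=Q(Q(e)y)=\Pi Q(e)$. For $a,b\in J$, (F1) gives $Q(a,b)=\Pi\,Q(a,b)Q(y)Q(e)$. Hence, in terms of the product of $J$,
$$\{a,Dy,b\}=(a\beta)b+(b\beta)a-(ab)\beta.$$
By the Peirce rules in $E^{(y)}$, the projection $\Pi$ commutes with multiplication by elements of $J$. Differentiating $ab=\{a,y,b\}$, we obtain
$$\Pi D(ab)=(\Pi Da)b+a(\Pi Db)+(a\beta)b+(b\beta)a-(ab)\beta.$$
This says that $\delta(a)=\Pi Da+\beta a$ is a derivation of the algebra $J$. By Theorem \ref{t local}, $\varphi\circ\delta=0$.

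The functional $\omega=\varphi\circ\Pi$ is continuous on $E$, and $\omega(e)=1$. It vanishes on $P$, because $P\cap J$ is a proper ideal of $J$. The equality $\varphi\delta\Pi=0$ reads
$$\omega D=\omega W_1,\qquad W_1=-[D,\Pi]-\varphi(\beta)\Id\in\MM(E).$$
By induction, $\omega D^n=\omega W_n$ for all $n$, where $W_{n+1}=W_1W_n-[D,W_n]\in\MM(E)$. In particular, $\omega D^j$ is continuous. Since $e\in S_j$, there is a sequence $x_n\to0$ with $D^jx_n\to e$ modulo $S_{j-1}$. As $S_{j-1}\subseteq P\subseteq\ker\omega$, we get $\omega(e)=0$. This contradiction proves the claim.

Thus $\sigma(D)=S_1\subseteq P$, and all the powers of $D$ are continuous modulo $P$. The set
$$P_0=\{x\in E:D^nx\in P\hbox{ for all }n\geq0\}$$
is then a closed $D$-invariant ideal. The derivation induced on $E/P_0$ has closed graph, because the maps $D^n:E/P_0\to E/P$ are continuous and separate points. Let $\gamma$ be its norm. For $x\in P$ and $y\in E$, the Leibniz rule gives
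$$D^n\big(x^{(n,y)}\big)\equiv n!\,(Dx)^{(n,y)}\pmod P,$$
where the powers are taken in $E^{(y)}$. Therefore
$$\|(Dx)^{(n,y)}+P\|\leq\frac{\gamma^n}{n!}\,\|x^{(n,y)}\|.$$
So $Dx+P$ is quasi-nilpotent in every homotope of $E/P$. It belongs to $\Rad(E/P)=\{0\}$, as required.\smallskip

In the general case we regard $E$ as a real triple. Extend the product trilinearly, and $D$ linearly, to the complexification $E_\CC$. Let $P'$ be the preimage in $E_\CC$ of $\Rad(E_\CC/P_\CC)$. The first part of the proof applies to $P'$, and shows that $D(P)$ and $\sigma(D)$ lie in $P'\cap E$. If $a\in P'\cap E$ and $y\in E$, then $B(a,y)$ is invertible on the complexification of $E/P$, and hence on $E/P$. Thus $a+P\in\Rad(E/P)$, and $a\in P$.
\end{proof}

\begin{corollary}\label{c primitive}
Every derivation on a Jordan-Banach triple, pair or algebra leaves invariant the Jacobson radical and each primitive ideal, and its separating space is contained in the radical.
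\end{corollary}

\begin{proof}
The quotients by the radical and by a primitive ideal are semisimple. A Jordan algebra is a triple, and its derivations and ideals are derivations and ideals of that triple. A Jordan pair $(V^+,V^-)$ gives the triple $V^+\oplus V^-$, with product
$$\{a,b,c\}=\big(\{a^+,b^-,c^+\},\{a^-,b^+,c^-\}\big).$$
Its radical is $\Rad V^+\oplus\Rad V^-$, and derivations and ideals of the pair give derivations and ideals of the triple. In each case Theorem \ref{t main} applies.
\end{proof}

For Jordan-Banach algebras we obtain the theorems of Singer-Wermer and Kleinecke-Shirokov modulo the radical, with no continuity assumption.

\begin{corollary}\label{c Singer-Wermer}
Let $D$ be a complex linear derivation on a complex Jordan-Banach algebra $J$.
\begin{enumerate}[$(a)$]
\item Every character of $J$ vanishes on $D(J)$. In particular, $D(J)\subseteq\Rad(J)$ whenever $J/\Rad(J)$ is associative.
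\item If $D^2a\in\Rad(J)$, then $Da$ is quasi-nilpotent.
\end{enumerate}
\end{corollary}

\begin{proof}
$(a)$ The kernel of a character is invariant, and the only complex linear derivation of $\CC$ is zero. If $J/\Rad(J)$ is associative, then $\Rad(J)$ is the intersection of the kernels of the characters.

$(b)$ Modulo the radical, $D$ is continuous and $D^n(a^n)=n!\,(Da)^n$. So $Da$ is quasi-nilpotent modulo the radical, and hence in $J$.
\end{proof}

Finally, let $A$ be an associative Banach algebra. A \emph{Jordan derivation} on $A$ is a linear map $D$ with $D(a^2)=(Da)a+a(Da)$. It is a derivation for the Jordan product $\frac12(ab+ba)$, and the radical of an associative algebra coincides with that of the associated Jordan algebra (see \cite{Mc}). Theorem \ref{t main} therefore gives the following result, whose case of ordinary derivations is the non-commutative Singer-Wermer statement recalled in \S 1.

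\begin{corollary}\label{c Jordan derivations}
Every Jordan derivation on a real or complex Banach algebra leaves each primitive ideal invariant, and is continuous modulo the radical.$\hfill\Box$
\end{corollary}

\end{document}
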